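\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Harm}{\operatorname{Harm}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Transitive spherical designs]{The Maximal Strength of Transitive Spherical Designs in Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $n$, we show that a spherical $12$-design in $\R^n$ can be an orbit of a finite group if and only if $n=2^m$, $n=3^m-1$, or $n=(2^{m+1}-4)/3$ with $m$ odd. In each of these dimensions the maximal strength of an orbit is exactly $15$. This includes, for all large $m$, a conjecture of Nebe, Rains and Sloane on the real Clifford groups. The proof uses the classification of the finite simple groups.
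\end{abstract}

\maketitle

\section{Introduction}

A finite non-empty subset $X$ of the unit sphere of $V=\R^n$ is a \emph{spherical $t$-design} if every polynomial of degree at most $t$ has the same mean on $X$ as on the sphere \cite{DGS}. The largest such $t$ is the \emph{strength} of $X$. The design is \emph{transitive} if it is an orbit of a finite group $G\le O(n)$. We call $G$ \emph{$s$-homogeneous} if all its orbits on the sphere are $s$-designs. Equivalently, every $G$-invariant polynomial of degree at most $s$ is constant on the sphere.

For $n\ge3$ the strength of a transitive design in $\R^n$ has a finite maximum $\tau(n)$, see \cite[1.14]{HP2}. Goethals and Seidel \cite{GS} showed that $\tau(4)\ge19$. Bannai \cite{Ban} raised the question of how $\tau(n)$ behaves as $n$ grows, and expected it to be bounded; see also \cite{HP1}. To our knowledge, the largest strength obtained so far in infinitely many dimensions is $11$. It comes from the real Clifford groups $\mathcal C_m=2^{1+2m}_+.O^+(2m,2)\le O(2^m)$ and is due to Sidelnikov \cite{Sid}. Nebe, Rains and Sloane \cite[Sect.\,4]{NRS} found a $15$-design among the orbits of $\mathcal C_2$, and conjectured the same for all $m\ge2$.

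The closest classification results concern groups with an irreducible symmetric power of degree at least $4$ \cite{GT}, unitary $t$-groups \cite{BNRT}, and groups all of whose orbits on Grassmannians are $4$-designs \cite{Tiep}. They rest on the irreducibility of a suitable module, which homogeneity does not provide.

In this article we find all large dimensions with $\tau(n)\ge12$, and the value of $\tau(n)$ there. The first two steps follow the pattern of Huber's classification of the flag-transitive Steiner $3$-designs \cite{Hu}. Transitivity on the design is first converted into homogeneity of the group. The finite simple groups then supply a list of candidates. These are tested against a divisibility condition, and against a Fisher-type inequality applied to configurations fixed by groups of transvections. The result reads as follows.

\begin{mthm}
There is a constant $n_0$ with the following property. Let $n\ge n_0$, and let an orbit of the finite group $G\le O(n)$ be a spherical $t$-design with $t\ge12$. Then $t\le15$, and $\langle G,-1\rangle$ has an irreducible normal subgroup $N$ for which one of the following holds:
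\begin{enumerate}
\item[(1)] $n=2^m$, the centre $Z(N)$ is cyclic, and $N/Z(N)$ is an elementary Abelian $2$-group;
\item[(2)] $n=3^m-1$, and $N$ is the image of $Sp(2m,3)$ on a Weil module of complex dimension $(3^m-1)/2$;
\item[(3)] $n=(2^{m+1}-4)/3$ with $m$ odd, and $N$ is the image of $SU(m,2)$ on the Weil module of complex dimension $(2^m-2)/3$.
\end{enumerate}
Conversely, in each of these dimensions $n\ge n_0$ there is a transitive spherical $15$-design. For $n=2^m$ it can be chosen as an orbit of $\mathcal C_m$.
\end{mthm}

Thus, for $n\ge n_0$, we have $\tau(n)=15$ in the three families and $\tau(n)\le11$ otherwise. We do not compute $n_0$, and the conjecture of \cite{NRS} is not decided here for small $m$.

\section{Definitions and Preliminary Results}

Let $\Harm_k$ be the space of real harmonic forms of degree $k$ on $V$, and let $\Harm_k^G$ be its subspace of $G$-invariants. An orbit $Gx$ is a $t$-design if and only if all elements of $\Harm_k^G$, $1\le k\le t$, vanish at $x$.

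An \emph{algebra} is a real subalgebra of $\operatorname{End}(V)$ which contains $1$ and is closed under transposition. It is therefore semisimple. For $H\le O(n)$, let $\A(H)$ be the algebra spanned by $H$.

The symbol $\epsilon$ denotes a positive absolute constant, not always the same. All limits refer to a sequence of groups with $n\to\infty$, and we pass to subsequences freely.

Our starting point is the spherical counterpart of the step from flag-transitivity to $2$-transitivity.

\begin{prop}[Bannai \cite{Ban}]\label{hom}
If an orbit $Gx$ is a $2s$-design, then $G$ is $s$-homogeneous.
\end{prop}

\begin{proof}
Let $f$ be an invariant of degree at most $s$. Then $(f-f(x))^2$ vanishes on $Gx$, so its mean on the sphere is zero.
\end{proof}

Overgroups inherit homogeneity. Hence it suffices to study $6$-homogeneous groups containing $-1$. These fall into two types.

\begin{prop}\label{list}
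Let $G$ be $6$-homogeneous with $-1\in G$, and let $n$ be large. Then $G$ is of one of the following types.

\smallskip
\noindent{\bf (A) Symplectic Type:} $G$ has an irreducible normal subgroup $N$ with cyclic centre $A$, such that $N/A$ is an elementary Abelian $p$-group of order $e^2$. Here $n\in\{e,2e\}$, and $n=2e$ if $|A|>2$.

\smallskip
\noindent{\bf (B) Almost Simple Type:} $G$ has an irreducible normal quasi-simple subgroup $L$.
\end{prop}

The proof is given at the end of this section, after some tools. The first is an instance of the linear programming bound of \cite{DGS}; compare \cite{BE} for families of subspaces. For $0<w<n$ put
\[
B(w,n)=\frac{n(n+2)(n-w+2)}{2w(w+2)},\qquad \theta=\frac wn .
\]

\begin{lem}\label{fisher}
Let $G$ be $6$-homogeneous, and let $\W$ be a finite $G$-invariant family of $w$-dimensional subspaces, repetitions being allowed.
\begin{enumerate}
\item[(a)] If a non-zero vector lies in $\mu$ members of $\W$, then $|\W|\ge\mu B(w,n)$.
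\item[(b)] If the orthogonal projections onto $\mu$ members commute pairwise, then $|\W|\ge\mu\theta B(w,n)$.
\item[(c)] If in \emph{(b)} the group is $8$-homogeneous, then $|\W|\ge\epsilon\mu\theta(1-\theta)^4n^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x$ uniform on the sphere, $u=|P_Wx|^2$ has the Beta distribution with parameters $w/2$ and $(n-w)/2$. Let $\varphi$ be a cubic polynomial which is non-negative on $[0,1]$. The invariant $\sum_{W\in\W}\varphi(|P_Wx|^2)$ is constant on the sphere. In (a) this gives
\[
|\W|\,\E\varphi(u)\ge\mu\varphi(1).
\]
Let $a$ and $\sigma^2$ be the mean and variance of the Beta distribution with parameters $w/2+1$ and $(n-w)/2$. For $\varphi(u)=u\,(\sigma^2+(1-a)(u-a))^2$ we obtain
\[
\frac{\varphi(1)}{\E\varphi(u)}=\frac1\theta\Big(1+\frac{(1-a)^2}{\sigma^2}\Big)=B(w,n).
\]
In (b), take an orthonormal basis of common eigenvectors of the $\mu$ projections. Comparing traces, some basis vector lies in at least $\mu\theta$ members. For (c) use $\varphi(u)=(u-\theta)^4$, whose mean is $O(n^{-2})$.
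\end{proof}

\begin{cor}\label{alg}
Let $G$ be $6$-homogeneous. Consider a $G$-invariant family of $c$ commutative algebras, $\mu$ of which commute with one another. Suppose that each has $k\ge2$ primitive idempotents, with the same list of ranks, and let $w$ be the least rank. Then
\[
\frac c\mu\ \ge\ \frac{(n+2)(n-w+2)}{2(w+2)}\ \ge\ \frac{kn}{12}.
\]
\end{cor}

\begin{proof}
Apply Lemma~\ref{fisher}\,(b) to the images of the primitive idempotents of rank $w$. For the second inequality use $n-w\ge n/2$ and $w+2\le3n/k$.
\end{proof}

\begin{lem}\label{irr}
Let $G$ be $4$-homogeneous, and let $\A\cong M_k(K)$ be an algebra, where $K\in\{\R,\C,\Hq\}$ and $k\ge2$. If distinct $G$-conjugates of $\A$ commute, then $\A$ is irreducible on $V$.
\end{lem}

\begin{proof}
Put $\delta=\dim K$. The traceless symmetric elements of $\A$ form a space of dimension $(k-1)(\delta k+2)/2$. Choose an orthogonal basis $(T_i)$ of it with $\tr T_i^2=n$, and put $\Phi_\A(x)=\sum_i\langle T_ix,x\rangle^2$. This does not depend on the basis, and its mean on the sphere is $(k-1)(\delta k+2)/(n+2)$.

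Let $P\in\A$ be a primitive orthogonal projection. Taking $T_1=(kP-1)/\sqrt{k-1}$, we see that $\Phi_\A\ge k-1$ at the unit vectors in the image of $P$. As the conjugates of $\A$ commute, some unit vector lies in such an image for every conjugate. The sum of the $\Phi_{\A^g}$ is constant on the sphere. Hence $n\le\delta k$.
\end{proof}

\begin{lem}\label{div}
If $G$ is $6$-homogeneous and $A$ is a cyclic normal subgroup, then for $n>6$
\[
n(n+2)(n+4)\ \bigm|\ 2^{10}\cdot15\cdot|G:A|.
\]
\end{lem}

\begin{proof}
By Corollary~\ref{alg}, $\A(A)$ is a field. If it is $\R$, then $|A|\le2$, and for all $x$
\[
\sum_{g\in G}\langle x,gx\rangle^6=\frac{15\,|G|\,|x|^{12}}{n(n+2)(n+4)} .
\]
In this case put $J=1$. Otherwise $\A(A)=\R[J]$ with $J^2=-1$, and
\[
\sum_{g\in G/A}\big(\langle x,gx\rangle^2+\langle Jx,gx\rangle^2\big)^3=\frac{48\,|G:A|\,|x|^{12}}{n(n+2)(n+4)} .
\]
Fix a prime $r$, and extend the $r$-adic valuation to $\R$, with valuation ring $\mathcal O$. Let $\Lambda$ be the $\mathcal O$-span of a non-zero orbit $\{y_i\}$ of the finite group $\langle G,J\rangle$. Choose $x\in\Lambda$ such that $|x|^2$ has least valuation; one of the $y_i$ or $y_i+y_j$ will do. By polarization, $2\langle y,z\rangle/|x|^2\in\mathcal O$ for all $y,z\in\Lambda$. So the relevant sum, multiplied by $2^6/|x|^{12}$, is a rational number in $\mathcal O$. Since $r$ was arbitrary, the claim follows.
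\end{proof}

\begin{proof}[Proof of Proposition~\ref{list}]
If $H\unlhd G$, then the centre of $\A(H)$ is a field by Corollary~\ref{alg}, so $\A(H)$ is simple. Let $A$ be a maximal Abelian normal subgroup. It is cyclic and contains $-1$, and its centralizer $G_0$ has index at most $2$. A line over the field $\A(A)$ has at most $|G:A|$ images. Thus $|G:A|\to\infty$ by Lemma~\ref{fisher}\,(a).

Let $N\unlhd G$ with $A<N\le G_0$ and $N/A$ elementary Abelian. Then $Z(N)=A$, so commutation is a non-degenerate symplectic form on $N/A$. Hence $|N/A|=e^2$, and $\A(N)$ is central simple of dimension $e^2$ over $\A(A)$. If $\A(N)$ is not a division algebra, Lemma~\ref{irr} gives type (A). Otherwise $A=\{\pm1\}$ and $N\cong Q_8$.

Let $L$ be a component of $G$, and let $E(G)$ be the product of all components. The algebras $\A(L)$ and $\A(LA)$ are simple, since their centres lie in that of $\A(E(G)A)$. If $\A(L)$ is not a division algebra, then $L$ is irreducible by Lemma~\ref{irr}. Its commutant is then a division algebra and contains no conjugate of $L$, so we have type (B). Otherwise $L\cong SL(2,5)$ and $\A(L)\cong\Hq$. In that case $A=\{\pm1\}$, for else $\A(LA)\cong M_2(\C)$ and $n=4$ by Lemma~\ref{irr}.

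Assume that neither type occurs. Let $M/A$ be the product of the minimal normal subgroups of $G/A$ lying in $G_0/A$. At most one of them comes from a group $Q_8$, since the product of two would give type (A). So $M=A$, or $M$ is a central product of $s\ge1$ groups $Q_8$ or $SL(2,5)$, each spanning a copy of $\Hq$. The group $C_{G_0}(M)/A$ is normal in $G/A$ and meets $M/A$ trivially. Hence $C_{G_0}(M)=A$, and $|G:A|\to\infty$ forces $s\ge2$.

Each factor determines at most six pairs $\pm J$ of imaginary unit quaternions: its elements of order $4$ for $Q_8$, and those commuting with an element of order $5$ for $SL(2,5)$. If $J,J'$ belong to different factors, then $JJ'$ is a symmetric involution of trace zero. The algebras $\R[JJ']$ form an invariant family with $c\le36\binom s2$. Fixing one $J$ in every factor gives $\mu=\binom s2$ commuting members. Corollary~\ref{alg} now bounds $n$, a contradiction.
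\end{proof}

\section{Cases with a Group of Symplectic Type}

In this section and the next, $G$ is $6$-homogeneous, $-1\in G$, and $n$ is large. We show that one of (1)--(3) holds and that $G$ is not $8$-homogeneous. By Proposition~\ref{hom}, this proves the first half of the Main Theorem. Let $G$ be of type (A).

\medskip
\emph{Case} (1): $p$ odd.
\smallskip

Here $\A(A)=\C$ and $n=2e$. Every $g\in N\setminus A$ has $p$ complex eigenspaces, which are permuted transitively by $N$. The algebras $\C[g]$ correspond to the $c=(e^2-1)/(p-1)$ points of the symplectic space $N/A$. A maximal isotropic subspace provides $\mu=(e-1)/(p-1)$ commuting ones. As $w\le2e/3$, Corollary~\ref{alg} gives
\[
e+1\ge\frac{(e+1)(2e+3)}{e+3},
\]
which is false.

\medskip
\emph{Case} (2): $p=2$.
\smallskip

This is part (1) of the Main Theorem. If $|A|>2$, let $\W$ consist of the $2(e^2-1)$ eigenspaces of the algebras $\C[g]$. Of these, $2(e-1)$ have commuting projections. If $|A|=2$, then $N$ is extraspecial, and we let $\W$ consist of the fixed spaces of its non-central involutions. There are at most $2e^2$ of them, and at least $e-2$ have commuting projections. In both situations $\theta=1/2$ and $|\W|/\mu=O(n)$. By Lemma~\ref{fisher}\,(c), $G$ is not $8$-homogeneous.

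\section{Cases with a Group of Almost Simple Type}

Let $G$ be of type (B) and put $S=L/Z(L)$. Let $U$ be an irreducible constituent of $V\otimes\C$ for $L$, of dimension $d$. Then $n=d$ if $U$ carries an invariant symmetric form, and $n=2d$ otherwise.

Since $|S|\to\infty$, we may discard the sporadic groups and the exceptional Schur multipliers \cite[Ch.\,5]{KL}. For $S$ of Lie type, unipotent subgroups of $S$ therefore lift canonically to $L$. If $Q\le L$ is Abelian and $l$ distinct characters of $Q$ occur in $U$, then $\A(Q)$ has at least $l/2$ primitive idempotents.

\medskip
\emph{Case} (1): $S=A_m$.
\smallskip

Let $g\in L$ be an element of order $5$ lying over a $5$-cycle. It is conjugate to $g^2$, so $\R[g]$ is not a field. Corollary~\ref{alg} yields $n=O(m^5)$. Faithful representations of $2.A_m$ have degree at least $2^{\lfloor(m-2)/2\rfloor}$ \cite{Schur}, so $L=A_m$. By \cite{Ras}, for large $m$ a non-trivial irreducible module of degree $O(m^5)$ belongs to a partition $(m-j,\nu)$ with $1\le j\le5$.

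The hook formula gives $n\ge\epsilon m^j$. By the branching rule, the fixed space of $A_{m-j}$ is non-zero and has dimension at most $j!$. It has at most $m^j$ images under $G$. Lemma~\ref{fisher}\,(a) now gives $m^j\ge\epsilon m^{3j}$, a contradiction.

\medskip
\emph{Case} (2): $S=PSL(m,q)$, $m\ge2$.
\smallskip

Let $Q$ be the group of transvections with a given axis. It has at most $4q^{m-1}$ conjugates under $G$. Its normalizer has orbits of length at least $(q^{m-1}-1)/2$ on its non-trivial characters. So Corollary~\ref{alg}, with $\mu=1$, shows that $n$ is bounded.

\medskip
\emph{Case} (3): $S=P\Omega^{(\pm)}(m,q)$, $m\ge5$.
\smallskip

This includes $PSp(4,q)$, $PSU(4,q)$, and all symplectic groups over fields of even order. Let $Q$ be the unipotent radical of the stabilizer of a singular point. It is Abelian of order $q^{m-2}$ and has $O(q^{m-2})$ conjugates under $G$. The orbits of a Levi complement on its non-trivial characters have length at least $\epsilon q^{m-3}$. Thus $\A(Q)$ has $k\ge\epsilon q^{m-3}$ primitive idempotents. By Corollary~\ref{alg},
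\[
k^2\le kn=O(q^{m-2}).
\]
Hence $q^{m-4}$ is bounded, and so is $|S|$.

\medskip
\emph{Case} (4): $S=PSp(2m,q)$ with $q$ odd, $m\ge3$, or $S=PSU(m,q)$ with $m\ge5$.
\smallskip

Every isotropic point of the natural module is the centre of a group $R$ of transvections, of order $q$. Let $c$ be the number of these groups. For a totally isotropic subspace $T$, let $Y_T$ be the Abelian group generated by the groups $R$ with centre in $T$. Take $T$ maximal, and let $\mu$ be the number of its points. The ratio $\gamma=c/\mu$ equals $q^{m-1}+1$ for unitary groups with $m$ even, and $q^m+1$ otherwise.

A character of $Y_T$ corresponds to a quadratic or Hermitian form on $T$. It is trivial on $R$ when the centre of $R$ is a zero of that form. As $\dim T\ge3$, respectively $\dim T\ge2$, such zeros exist. Hence $R$ has non-zero fixed vectors in $V$. Moreover, at least $(q-1)/2$ non-trivial characters of $R$ occur. So $\A(R)$ has $k\ge\max(2,(q-1)/4)$ primitive idempotents, and Corollary~\ref{alg} gives $n=O(q^{m-1})$.

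By \cite{TZ}, a non-trivial irreducible module which is not a Weil module has dimension at least $\epsilon q^{2m-1}$ in the symplectic case, and at least $\epsilon q^{2m-4}$ in the unitary case. Therefore $U$ is a Weil module.

We recall the following facts from \cite{Ger}. A total Weil module $\omega$ of $Sp(2m,q)$ consists of the functions on $\F_q^m$. It splits into the even and the odd functions, of dimensions $(q^m\pm1)/2$. The total Weil module $\omega$ of $GU(m,q)$ has the character
\[
g\mapsto(-1)^m(-q)^{\dim\ker(g-1)}.
\]
The scalars split it into the Weil modules $U_0,\dots,U_q$ of $SU(m,q)$, where $U_0$ is their fixed space. For any totally isotropic $T$, the fixed space of $Y_T$ in $\omega$ is the total Weil module of $T^\perp/T$, compatibly with these decompositions.

In particular, the fixed space of $R$ in $U$ is the corresponding Weil module of $Sp(2m-2,q)$ or $SU(m-2,q)$. Put $\rho=q$ in the symplectic case and $\rho=q^2$ in the unitary case. The family $\W$ of the fixed spaces of all groups $R$ then has
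\[
\theta\sim1/\rho,\qquad B(w,n)\sim n\rho(\rho-1)/2 .
\]
We have $d\sim q^m/2$, respectively $d\sim q^m/(q+1)$. Lemma~\ref{fisher}\,(b) thus yields
\begin{equation}\label{ratio}
\frac nd\le(1+o(1))\cdot
\begin{cases}
4/(q-1)&\text{for }Sp(2m,q),\\
2/(q(q-1))&\text{for }SU(m,q),\ m\text{ even},\\
2/(q-1)&\text{for }SU(m,q),\ m\text{ odd}.
\end{cases}
\end{equation}

Suppose that $Y_T$, with $T$ maximal, has a non-zero fixed vector in $U$. Then Lemma~\ref{fisher}\,(a) allows us to divide the right side of \eqref{ratio} by $\rho$, which makes it smaller than $1$. This excludes the even functions, the module $U_0$ for $m$ even, and the modules $U_i$, $i\ne0$, for $m$ odd. By \eqref{ratio}, the following remain:
\begin{enumerate}
\item[(i)] the odd functions, with $q=3$, or with $q=5$ and $n=d$;
\item[(ii)] $U_i$ for $m$ even and $i\ne0$, with $q=2$ and $n=d$;
\item[(iii)] $U_0$ for $m$ odd, with $q=2$, or with $q=3$ and $n=d$.
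\end{enumerate}
An invariant symmetric form on $U$ restricts non-degenerately to the fixed space of $R$. By induction it would give such a form on a module of dimension $4$, $2$, $5$, $10$ or $6$ for $Sp(4,3)$, $SL(2,5)$, $SU(4,2)$, $SU(5,2)$ or $SU(3,3)$, respectively. None of these modules has one \cite{Atlas}. So $n=2d$ throughout, and we arrive at parts (2) and (3) of the Main Theorem.

In both parts $\gamma=O(n)$, and $\theta$ tends to $1/3$ or $1/4$. By Lemma~\ref{fisher}\,(c), $G$ is not $8$-homogeneous.

\medskip
\emph{Case} (5): $S=PSU(3,q)$, or $S$ of exceptional Lie type.
\smallskip

We may fix the type and let $q\to\infty$. Put $\xi=\sqrt q$ for the Suzuki and Ree groups, and $\xi=q$ otherwise. The simply connected group has order $\Pi(\xi)$, where the non-zero roots of the polynomial $\Pi$ are roots of unity. By Lusztig's theory, its character degrees are values at $\xi$ of finitely many real polynomials dividing $\Pi$, see \cite[Ch.\,2]{GM}. So we may assume that $n=P(\xi)$ for a fixed divisor $P$ of $\Pi$, of degree $D\ge1$.

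The group $C_G(L)$ is a finite subgroup of $\Hq^*$. It therefore has a characteristic cyclic subgroup of index dividing $120$. By Lemma~\ref{div}, both $n+2$ and $n+4$ divide a fixed multiple of $\Pi(\xi)\,|\Out S|$, where $|\Out S|=O(\log q)$.

We claim that all roots of $P+2$ and $P+4$ are roots of $\Pi$. Use the integer variable $y=q$, or $y=\sqrt{q/p}$ for the Suzuki and Ree groups in characteristic $p$. In this variable our polynomials have rational coefficients. Suppose that $P+2$ or $P+4$ has a non-constant factor $P_1\in\mathbb Z[y]$ coprime to $\Pi$. The greatest common divisor of the values of $P_1$ and $\Pi$ is bounded. Hence $P_1(y)=O(\log q)$, which is absurd.

So the non-zero roots of the real polynomials $P$, $P+2$, $P+4$ in the variable $\xi$ lie on the unit circle. If $\lambda>0$ is their leading coefficient, then their constant terms lie in $\{-\lambda,0,\lambda\}$. Hence $\lambda=2$ and $P(0)=-2$. The coefficient sequence of $P$ is then antisymmetric, while that of $P+4$ is symmetric. It follows that
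\[
P=2(\xi^D-1),\qquad P+4=2(\xi^D+1).
\]
Thus every $2D$-th root of unity is a root of $\Pi$. The table gives the lower bound for $D$ from \cite{LS}, and the largest $j$ for which $\xi^{2j}-1$ divides $\Pi$.
\[
\begin{array}{c|ccccccccccc}
&{}^2\!A_2&{}^2\!B_2&{}^2G_2&G_2&{}^3\!D_4&F_4&{}^2\!F_4&E_6&{}^2\!E_6&E_7&E_8\\ \hline
D\ge&2&3&4&3&5&8&11&11&11&17&29\\
j&1&1&2&3&3&6&4&6&6&9&15
\end{array}
\]
Only $S=G_2(q)$ with $n=2(q^3-1)$ is left. For large $q$, a non-trivial degree below $q^4/2$ equals $q^3\pm1$, and occurs only if $3\nmid q$ \cite{Lue}. Hence $d=q^3-1$ and $3\nmid q$.

A long root subgroup $R$ is the centre of a special group of order $q^5$, whose irreducible characters non-trivial on $R$ have degree $q^2$. The $q-1$ non-trivial characters of $R$ are conjugate. So each of them has multiplicity $q^2$ in $U$, and the fixed space of $R$ in $V$ has dimension $w=2(q^2-1)$.

There is also a normal subgroup of order $q^2$ in a maximal parabolic subgroup which is the union of $q+1$ long root subgroups. Its non-trivial characters are all conjugate. As $q^2-1\nmid d$, it fixes a non-zero vector. There are $(q^6-1)/(q-1)$ long root subgroups, so Lemma~\ref{fisher}\,(a) gives
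\[
\frac{q^6-1}{q^2-1}\ge B(w,n)\sim q^5,
\]
a contradiction.

\section{Existence of the Designs}

We first prove a criterion, and then verify it for the three families. On polynomials we use the inner product $\E f(z)g(z)$, where $z$ is a standard Gaussian vector. An element $h\in\Harm_k$ is given by a traceless symmetric tensor, and $h(z)$ lies in the $k$-th Wiener chaos.

We need the fourth moment theorem of Nualart and Peccati, in the multivariate form of Peccati and Tudor \cite[Thms.\,5.2.7 and 6.2.3]{NP}. It concerns a sequence of random vectors whose components lie in Wiener chaoses of fixed orders. Suppose that the covariance matrices converge, and that for the kernel $h$ of each component, of order $k$, the contractions $h\otimes_rh$, $1\le r<k$, tend to zero in norm. Then the vectors converge in law to a centred Gaussian vector.

\begin{lem}\label{exist}
Let $N\unlhd G\le O(n)$ run through a sequence of finite groups with $-1\in G$ and $n\to\infty$. Suppose that
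\begin{enumerate}
\item[(a)] the least degree $\delta$ of a non-trivial real irreducible representation of $N$ tends to infinity;
\item[(b)] $\dim\Harm_k^N$ is bounded for $k\le14$;
\item[(c)] $\Harm_k^N=0$ for $k=1,2,3,4,5,7$, while $\Harm_6^N$ is a cyclic $G$-module, possibly zero, with $\Harm_6^G=0$.
\end{enumerate}
Then all but finitely many of the groups $G$ have an orbit which is a $15$-design.
\end{lem}

\begin{proof}
It suffices to find such a group in every subsequence. So we may assume that all dimensions below are constant.

Put $\mathcal E_k=\Harm_k^N$ for $k=6,8,10$. For $k=12,14$, let $\mathcal E_k$ consist of the elements of $\Harm_k^N$ orthogonal to all products $fg$ with $f\in\mathcal E_6$ and $g\in\mathcal E_{k-6}$. Choose orthonormal bases of these five spaces, and list their members as $h_1,\dots,h_l$, of degrees $k_1,\dots,k_l$. Let $h_1,\dots,h_s$ be the basis of $\mathcal E_6$.

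Since $\mathcal E_6\cong\R^s$ is cyclic, there is $\phi\in\R^s$ such that the $G$-average of $\phi\phi^{T}$ is the identity matrix. Indeed, take $\phi=\Sigma^{-1/2}\psi$, where $\psi$ is a generator and $\Sigma$ is the average of $\psi\psi^T$. As $|\phi|^2=s$, we may assume that $\phi$ converges. Put $\phi_j=0$ for $j>s$, and $\kappa=1/\big(n(n+2)\cdots(n+10)\big)$. We will find a unit vector $x$ with
\begin{equation}\label{system}
h_j(x)=\phi_j\sqrt\kappa\qquad(1\le j\le l).
\end{equation}

Let $h\in\mathcal E_k$ have norm one, and let $1\le r\le k/2$. Regard its tensor as a map $T:\Sym^rV\to\Sym^{k-r}V$. This map commutes with $N$ and factors through the projection onto $\Harm_r$. It vanishes on $\Harm_r^N$: by (c) for $r\ne6$, and by the definition of $\mathcal E_k$ for $r=6$. Every non-zero eigenvalue of $T^*T$ therefore has multiplicity at least $\delta$. Hence
\[
\|h\otimes_rh\|^2=\tr\big((T^*T)^2\big)\le(\tr T^*T)^2/\delta\longrightarrow0 .
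\]
The contraction of order $k-r$ has the same norm.

Let $Z$ be an $n\times(l+1)$ matrix of independent standard Gaussians. Define random forms $p_j(y)=h_j(Zy)$ in $y=(y_0,\dots,y_l)$. Then
\[
\E\,p_i(y)p_j(y')=\delta_{ij}\langle y,y'\rangle^{k_j}.
\]
Forms of given degrees are determined by finitely many values. By the theorem quoted above, $(p_1,\dots,p_l)$ converges in law to a tuple of independent Gaussian forms with these covariances. Their coefficients are independent and have positive variances. So the limit law charges every non-empty open set of tuples of forms of degrees $k_1,\dots,k_l$.

On the cube $y_0=1$, $|y_j|\le1$, put
\[
\Psi_j(y)=p_j(y)-\phi_j\sqrt\kappa\,|Zy|^6 .
\]
Here $\sqrt\kappa\,|Zy|^6\to|y|^6$ uniformly in probability. Since $y_jy_0^{k_j-1}+\phi_j|y|^6$ is a form of degree $k_j$, for large $n$ there is a positive probability that $|\Psi_j(y)-y_j|<1$ on the whole cube, for all $j$. In that event the map $y\mapsto(y_j-\Psi_j(y))_j$ sends the cube to itself. By Brouwer's theorem the $\Psi_j$ have a common zero $y$. Almost surely $Z$ is injective, and then $x=Zy/|Zy|$ satisfies \eqref{system}.

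It remains to show that every $h\in\Harm_k^G$, $1\le k\le15$, vanishes at $x$. There are no such invariants for $k$ odd or $k\le6$, and the claim is clear for $k=8,10$. Let $k=12$, and afterwards $k=14$. Write $h=h'+h''$, where $h'\in\mathcal E_k$ and $h''$ is the harmonic projection of
\[
F=\sum_{i\le s}h_ig_i,\qquad g_i\in\mathcal E_{k-6}.
\]
By averaging we may take the tensor $\sum h_i\otimes g_i$ to be $G$-invariant. We have $h'(x)=0$, and the harmonic components of $F$ of degrees $1,\dots,k-1$ vanish at $x$ by the previous steps. So $h(x)$ is the difference between $F(x)$ and the mean of $F$ on the sphere.

For $k=12$ we have $F=\sum b_{ij}h_ih_j$ with a $G$-invariant matrix $b$. Then $F(x)=\kappa\,\phi^Tb\phi=\kappa\tr b$, which is the mean of $F$. For $k=14$ both $F(x)$ and the mean are zero.
\end{proof}

In each case below, $N$ is perfect and has a unique simple quotient, whose order tends to infinity. So (a) follows from Jordan's theorem. The description of invariants by self-dual codes goes back to Runge, see \cite{NRS}, and the vectors used in Case (3) are of the kind studied in \cite{GNW}. For earlier work on tensor products of Weil modules see \cite{MT}.

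\medskip
\emph{Case} (1): $n=2^m$.
\smallskip

Let $G=\mathcal C_m$, and let $N=2^{1+2m}_+.\Omega^+(2m,2)$ be its subgroup of index $2$. The $N$-invariant forms of degree $k$ lie in the span of the weight enumerators of the self-orthogonal binary codes of length $k$ \cite[Thm.\,4.6]{NRS}. This gives (b). By Bachoc \cite[Sect.\,5]{Bac}, for large $m$ the groups $N$ and $O(n)$ have the same invariants in $V^{\otimes k}$, $k\le6$. As $-1\in N$, this gives (c).

\medskip
\emph{Case} (2): $n=3^m-1$.
\smallskip

Let $V$ be the space of odd complex functions on $\F_3^m$, let $N$ be the image of $Sp(2m,3)$, and put $G=\langle N,-1\rangle$. Fix $a$ and $b$, and let $m>a+b$. The module $\omega^{\otimes a}\otimes\bar\omega^{\otimes b}$ consists of the functions on $m\times(a+b)$ matrices over $\F_3$. Give $\F_3^{a+b}$ the form $\operatorname{diag}(1^a,(-1)^b)$. For a subspace $C$, let $1_C$ be the indicator function of the matrices with all rows in $C$.

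An invariant function is fixed by the unipotent radical of the Siegel parabolic subgroup, so it is supported on matrices with totally isotropic row space. It is also fixed by $SL(m,3)$, so it depends only on the row space. Hence it is a combination of functions $1_C$ with $C\subseteq C^\perp$. This proves (b).

The function is also fixed by a multiple of the Fourier transform, which sends $1_C$ to a non-zero multiple of $1_{C^\perp}$. Let $C$ be minimal among the subspaces that occur. The transform is then non-zero at a matrix with row space $C^\perp$, and so $C=C^\perp$. Therefore the invariants of bidegree $(a,b)$ on $V$ are spanned by the polynomials
\[
F_C(x)=\sum x(v_1)\cdots x(v_a)\,\overline{x(v_{a+1})}\cdots\overline{x(v_{a+b})},\qquad C=C^\perp,
\]
where the sum extends over the matrices $(v_1|\cdots|v_{a+b})$ with all rows in $C$. In particular $a+b$ is even. Permuting the coordinates of $C$ within one of the two blocks preserves $F_C$. Negating a coordinate changes its sign, because $x$ is odd.

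Let $a+b\le6$, and suppose that $C$ has a non-zero word supported in one block. Then it has such a word of weight $3$: the weight is $3$ or $6$, and if a block has length $6$, then $C$ has a non-zero word with a zero coordinate. Up to signs and order, the word is $(1,1,1)$ on three coordinates. Every word of $C$ satisfies $c_1+c_2+c_3=0$ there. So the map
\[
(c_1,c_2,c_3)\mapsto(-c_2,-c_1,-c_3)=(c_1,c_2,c_3)+c_3(1,1,1)
\]
preserves $C$. It involves three sign changes, and thus $F_C=0$.

If there is no such word, then $a=b\le3$ and $C$ is the graph of an isometry of $\F_3^a$. This isometry is monomial, since the vectors of norm $1$ have weight $1$. Then $F_C=\pm|x|^{2a}$. Hence $\Harm_k^N=0$ for $1\le k\le7$, which gives (c).

\medskip
\emph{Case} (3): $n=(2^{m+1}-4)/3$, $m$ odd.
\smallskip

Let $N$ be the image of $SU(m,2)$ on $U=U_0$. Its character is real, and we saw in Section 4 that $U$ has no invariant symmetric form. So $U$ is symplectic, and the underlying real space $V$ has commutant $\Hq$. Let $G$ be generated by $N$ and the binary icosahedral group in $\Hq^*$.

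By the character formula, the dimension of the space of invariants in $\omega^{\otimes2j}$ is the number of orbits of $SU(m,2)$ on $j$-tuples of vectors of $\F_4^m$. For $m>2j$, Witt's theorem and the Gaussian binomial theorem show that this number is
\[
\sum_{r=0}^j\genfrac{[}{]}{0pt}{}{j}{r}_4\,2^{r^2}=\prod_{i=1}^j(2^{2i-1}+1).
\]
It does not depend on $m$. Since tensor squares embed invariants of odd degree into even degree, (b) follows. The product is also the number of Hermitian self-dual codes $C\le\F_4^{2j}$.

The module $\omega$ extends to $E\rtimes GU(m,2)$, where $E$ is extraspecial, $E/Z(E)=\F_4^m$, and squaring is given by the Hermitian norm \cite{Ger}. On $\omega^{\otimes2j}$ acts the central product of $2j$ copies of $E$. In this group the preimage of $\F_4^m\otimes C$ is elementary Abelian. The scalars of $GU(m,2)$, of order $3$, leave invariant a unique complement $E_C$ to $\{\pm1\}$ in it. The fixed space of $E_C$ is a line, spanned by a unit vector $s_C$. This line is stable under $GU(m,2)$, so $s_C$ is fixed by the perfect group $SU(m,2)$.

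The projection onto $s_C$ is the average of $E_C$. Taking traces, we find $|\langle s_C,s_{C'}\rangle|\le2^{-m}$ for $C\ne C'$. For large $m$ the $s_C$ are thus an almost orthonormal basis of the invariants.

Let $j\le7$ be odd, and suppose that $y\in\omega^{\otimes j}$ is an invariant unit vector. Then $|\langle y\otimes y,s_C\rangle|\ge\epsilon$ for some $C$. But the subcode of $C$ on the first $j$ coordinates has dimension at most $(j-1)/2$. So the partial trace of the projection onto $s_C$, taken over the last $j$ factors, has norm at most $2^{-mj}4^{m(j-1)/2}=2^{-m}$. This gives $|\langle y\otimes y,s_C\rangle|^2\le2^{-m}$, a contradiction. Hence $\Harm_k^N=0$ for odd $k\le7$.

Now $U^{\otimes2j}$ is the fixed space of the group $(\F_4^*)^{2j}$, which permutes the lines $\C s_C$ as it permutes the codes. So the number of orbits on codes bounds the dimension of the invariants in $U^{\otimes2j}$. For $j=1,2,3$ there are $3$, $27$ and $891$ codes. The direct sums of codes of length $2$ account for $3$, $27$ and $405$ of them, in $1$, $3$ and $15$ orbits. The other $486$ codes of length $6$ are indecomposable. They are therefore fixed only by scalars, and form two orbits.

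The group $Sp(U)$ has $1$, $3$ and $15$ independent invariants in these degrees. Thus $N$ has no further invariants in $U^{\otimes2}$ and $U^{\otimes4}$. Those in $U^{\otimes6}$ form an $S_6$-module of dimension at most $2$, hence a sum of trivial and sign modules.

We have $V\otimes\C=U\otimes\C^2$, and the compact form of $Sp(U)$ is transitive on the sphere. It follows that $\Harm_2^N=\Harm_4^N=0$. As $\Lambda^6\C^2=0$, the module $\Harm_6^N\otimes\C$ is a sum of at most two copies of $\Sym^6\C^2$. For the icosahedral group $A_5$, the latter is the sum of two real irreducible modules, of dimensions $3$ and $4$. So $\Harm_6^N$ is a summand of the regular module of $A_5$ without invariants. This gives (c).

\medskip
Lemma~\ref{exist} now provides a transitive $15$-design in every large dimension of the three families, and the Main Theorem is proved.

\begin{thebibliography}{99}

\bibitem{Bac} C.~Bachoc, \emph{Designs, groups and lattices}, J. Th\'eor. Nombres Bordeaux \textbf{17} (2005), 25--44.

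\bibitem{BE} C.~Bachoc and M.~Ehler, \emph{Tight $p$-fusion frames}, Appl. Comput. Harmon. Anal. \textbf{35} (2013), 1--15.

\bibitem{Ban} E.~Bannai, \emph{Spherical $t$-designs which are orbits of finite groups}, J. Math. Soc. Japan \textbf{36} (1984), 341--354.

\bibitem{BNRT} E.~Bannai, G.~Navarro, N.~Rizo, and P.~H. Tiep, \emph{Unitary $t$-groups}, J. Math. Soc. Japan \textbf{72} (2020), 909--921.

\bibitem{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker, and R.~A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, Oxford, 1985.

\bibitem{DGS} P.~Delsarte, J.~M. Goethals, and J.~J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{GM} M.~Geck and G.~Malle, \emph{The Character Theory of Finite Groups of Lie Type}, Cambridge Univ. Press, Cambridge, 2020.

\bibitem{Ger} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977), 54--101.

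\bibitem{GS} J.~M. Goethals and J.~J. Seidel, \emph{Cubature formulae, polytopes, and spherical designs}, in: The Geometric Vein, Springer, New York, 1981, 203--218.

\bibitem{GNW} D.~Gross, S.~Nezami, and M.~Walter, \emph{Schur--Weyl duality for the Clifford group with applications}, Comm. Math. Phys. \textbf{385} (2021), 1325--1393.

\bibitem{GT} R.~M. Guralnick and P.~H. Tiep, \emph{Symmetric powers and a problem of Koll\'ar and Larsen}, Invent. Math. \textbf{174} (2008), 505--554.

\bibitem{HP1} P.~de~la Harpe and C.~Pache, \emph{Spherical designs and finite group representations (some results of E.~Bannai)}, European J. Combin. \textbf{25} (2004), 213--227.

\bibitem{HP2} P.~de~la Harpe and C.~Pache, \emph{Cubature formulas, geometrical designs, reproducing kernels, and Markov operators}, Progr. Math. \textbf{248}, Birkh\"auser, Basel, 2005, 219--267.

\bibitem{Hu} M.~Huber, \emph{The classification of flag-transitive Steiner $3$-designs}, Adv. Geom. \textbf{5} (2005), 195--221.

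\bibitem{KL} P.~B. Kleidman and M.~W. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge Univ. Press, Cambridge, 1990.

\bibitem{LS} V.~Landazuri and G.~M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{Lue} F.~L\"ubeck, \emph{Smallest degrees of representations of exceptional groups of Lie type}, Comm. Algebra \textbf{29} (2001), 2147--2169.

\bibitem{MT} K.~Magaard and P.~H. Tiep, \emph{Irreducible tensor products of representations of finite quasi-simple groups of Lie type}, in: Modular Representation Theory of Finite Groups, de Gruyter, Berlin, 2001, 239--262.

\bibitem{NRS} G.~Nebe, E.~M. Rains, and N.~J.~A. Sloane, \emph{The invariants of the Clifford groups}, Des. Codes Cryptogr. \textbf{24} (2001), 99--122.

\bibitem{NP} I.~Nourdin and G.~Peccati, \emph{Normal Approximations with Malliavin Calculus}, Cambridge Univ. Press, Cambridge, 2012.

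\bibitem{Ras} R.~Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem{Schur} I.~Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. \textbf{139} (1911), 155--250.

\bibitem{Sid} V.~M. Sidelnikov, \emph{Orbital spherical $11$-designs in which the initial point is a root of an invariant polynomial}, St. Petersburg Math. J. \textbf{11} (2000), 673--686.

\bibitem{Tiep} P.~H. Tiep, \emph{Finite groups admitting Grassmannian $4$-designs}, J. Algebra \textbf{306} (2006), 227--243.

\bibitem{TZ} P.~H. Tiep and A.~E. Zalesskii, \emph{Minimal characters of the finite classical groups}, Comm. Algebra \textbf{24} (1996), 2093--2167.

\end{thebibliography}
\end{document}
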